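\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand*{\C}{\mathcal C}
\newcommand*{\YD}{\mathcal{YD}}
\newcommand*{\MMM}{\mathcal M}
\newcommand*{\CC}{\mathbb C}
\newcommand*{\FF}{\mathbb F}
\newcommand*{\ZZ}{\mathbb Z}
\newcommand*{\VV}{\mathbb V}
\newcommand*{\II}{\mathbf 1}
\newcommand*{\Vect}{\mathbf{Vec}}
\newcommand*{\sVect}{\mathbf{sVec}}
\newcommand*{\Rep}{\operatorname{Rep}}
\newcommand*{\Hom}{\operatorname{Hom}}
\newcommand*{\Aut}{\operatorname{Aut}}
\newcommand*{\Id}{\operatorname{Id}}
\newcommand*{\GL}{\operatorname{GL}}
\newcommand*{\RT}{\operatorname{RT}}
\newcommand*{\pr}{\operatorname{pr}}
\newcommand*{\sgn}{\operatorname{sgn}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
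\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title[Complete invariants of modular categories]{Twisted Yetter-Drinfel$'$d modules\\ and complete invariants of modular categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A modular category is not determined by its modular data. Several richer lists of invariants have been proposed instead, based on the Whitehead link, on the Borromean rings, and on surfaces of small genus. We show that no list of this kind is complete. For every~$N$ we construct arbitrarily many inequivalent unitary modular categories with the same invariants for all links with at most~$N$ components, and with isomorphic mapping class group representations for all surfaces of complexity at most~$N$. They consist of twisted Yetter-Drinfel$'$d modules over a $p$-group. Any $N$ simple modules are representations of a smaller crossed module, where the twist no longer affects their braidings. In the opposite direction, we prove that the invariants of all links together determine a modular category, and that those of closed $3$-manifolds determine it up to an explicit change of signs.
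\end{abstract}

\keywords{Modular category, modular data, Yetter-Drinfel$'$d module, crossed module of groups, link invariant, mapping class group, Morita equivalence}

\subjclass[2020]{18M20, 57K16, 16T25, 20J06}

\maketitle

\section{Introduction}

A \textit{modular category} is a ribbon fusion category~$\C$ for which the invariants of the Hopf link form an invertible matrix; we work over~$\CC$ throughout. Such a category assigns a number
$$\langle L; a_1,\ldots,a_k\rangle_{\C}$$
to every framed oriented link~$L$ whose components are colored by simple objects $a_1,\ldots,a_k$. It also produces invariants of $3$-manifolds and representations of mapping class groups \cite{RT,Turaev}. These constructions can be read backwards. For a fixed link, the array of numbers above is an invariant of~$\C$, defined up to a relabeling of the simple objects. Unlike the associator and the braiding, it involves no choice of bases. For the classification of modular categories, and of the topological phases of matter they describe, one would like a short list of such invariants which is \textit{complete}, i.e., determines~$\C$ up to equivalence. Three candidates have received particular attention:

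\begin{description}[leftmargin=7mm]
\item[Candidate 1] The \textit{modular data} $(S,T)$ record the invariants of the Hopf link and of the framed unknots. M.~Mignard and P.~Schauenburg~\cite{MS} showed that they are not complete. Their counterexamples are twisted doubles of the groups $\ZZ/q \rtimes \ZZ/p$.

\item[Candidate 2] One can add \textit{a few more links}. P.~Bonderson, C.~Delaney, C.~Galindo, E.~Rowell, A.~Tran, and Z.~Wang~\cite{BDGRTW} separated the smallest of these counterexamples using the matrix~$W$ of the Whitehead link, and asked whether the triple $(S,T,W)$ is complete. A.~Kulkarni, Mignard, and Schauenburg~\cite{KMS} separated all of them using~$T$ and the Borromean rings. Further small knots and links are studied in \cite{DT,DKP}.

\item[Candidate 3] One can add \textit{mapping class group representations} for a few more surfaces, such as the punctured torus or the surface of genus two. These too see more than the modular data \cite{BDGRTW,WW}.
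\end{description}

The three lists have a common feature. They involve only links, in~$S^3$ or in mapping tori, whose complements have first homology of bounded rank. As far as we know, it has remained open whether some list with this feature is complete.

In this paper we show that none is. For every~$N$ we construct arbitrarily many pairwise inequivalent unitary modular categories, with a common labeling of their simple objects (Theorem~\ref{thm:Many}), which have
\begin{itemize}
\item the same invariants for all links with at most~$N$ components, whatever their number of crossings (Theorem~\ref{thm:Links});
\item the same invariants for all links~$L$ in all closed $3$-manifolds~$Y$ such that $H_1(Y \setminus L;\ZZ)$ is generated by~$N$ elements (Theorem~\ref{thm:Manifolds});
\item isomorphic mapping class group representations in genus~$g$ with~$k$ marked points, whenever $2g+k+1 \le N$ (Corollary~\ref{cor:MCG}).
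\end{itemize}
The case $N=2$ answers the question from~\cite{BDGRTW} in the negative.

Our starting point is an observation of V.~Lebed and F.~Wagemann~\cite{LW}. They write the braidings on Yetter-Drinfel$'$d modules, on shelves, and on representations of crossed modules in the single form
\begin{align}\label{eqn:LW}
\sigma(m \otimes n) = n_{(0)} \otimes m \ast \pi(n_{(1)}).
\end{align}
Here one object coacts, a possibly different one acts, and the two communicate through a connecting map~$\pi$. The braiding thus uses only that part of the action which~$\pi$ can reach. For modules over a group~$G$ graded by a normal subgroup~$K$, it forgets everything outside~$K$. In Section~\ref{sec:YD} we carry this over to modules twisted by a $3$-cocycle~$\omega$. In Section~\ref{sec:Fibre} we build a $p$-group with many classes~$\omega$ that become trivial, in a controlled way, on the normal subgroup generated by any~$N$ elements. Section~\ref{sec:Manifolds} treats $3$-manifolds and surfaces.

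Section~\ref{sec:Cat} shows that the bound~$N$ is the only obstacle. The invariants of all links determine an arbitrary modular category (Theorem~\ref{thm:AllLinks}). The invariants of closed $3$-manifolds, which carry no colors at all, determine it up to a change of signs along a $\ZZ/2$-grading (Theorem~\ref{thm:Closed}). In particular, two unitary fusion categories have the same Turaev-Viro invariants if and only if they are Morita equivalent (Corollary~\ref{cor:TV}). The separating power of Turaev-Viro invariants was previously studied for Tambara-Yamagami categories \cite{TuraevVainerman,BasakJohnson}.

Several of our tools have relatives in the literature. Twisted doubles are the source of counterexamples already in~\cite{MS}. Cohomology classes vanishing on all small subgroups are familiar in degree two from the Bogomolov multiplier, which A.~Davydov~\cite{Davydov} related to autoequivalences of doubles. Comparing a cubic number of structures with a quadratic number of identifications goes back to G.~Higman~\cite{Higman}. Invariant theory was applied to fusion categories by T.~Hagge and M.~Titsworth~\cite{HT}, and to semisimple Hopf algebras in \cite{DKS,Meir}. Our proof of Theorem~\ref{thm:AllLinks} follows their scheme; the additional point is that for a modular category every polynomial invariant comes from links. The passage to closed manifolds imitates the argument by which L.~Lov\'asz~\cite{Lovasz} recovers a finite structure from homomorphism counts.

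\section{Twisted Yetter-Drinfel$'$d modules}\label{sec:YD}

We first fix our conventions, which follow \cite{Turaev,BK,EGNO}. All links are framed and oriented, and all $3$-manifolds are connected and oriented.

\begin{definition}[Modular vocabulary]\label{def:Modular}
$ $

Let~$\C$ be a modular category.
\begin{itemize}
\item We write~$I$ for a set of representatives of its simple objects, $d_a$ and~$\theta_a$ for their dimensions and twists, and $s_{ab}$ for the invariants of the $0$-framed Hopf link. The numbers~$d_a$ and $\dim \C = \sum_{a \in I} d_a^2$ are non-zero.
\item Link invariants are normalized to be~$1$ on the empty link, and are extended linearly in each color. The \emph{Kirby color} is $\Omega = \sum_{a \in I} d_a\, a$.
\item Choose a square root~$D$ of $\dim \C$, and put $\kappa = D^{-1}\sum_a \theta_a d_a^2$. Let~$Y$ be obtained by surgery on a $k$-component link $L' \subset S^3$ whose linking matrix has signature $\sgn L'$. For a colored link~$L$ disjoint from~$L'$, the \emph{Reshetikhin-Turaev invariant} is
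\begin{align}\label{eqn:RT}
\RT_{\C}(Y,L) = D^{-k-1}\kappa^{-\sgn L'}\, \langle L' \cup L\rangle_{\C},
\end{align}
where every component of~$L'$ is colored by~$\Omega$.
\end{itemize}
\end{definition}

Now take a finite group~$G$ and a normalized $3$-cocycle $\omega \colon G^3 \to U(1)$. We write $g^x = x^{-1}gx$. Let $\Vect_G^\omega$ be the category of finite-dimensional $G$-graded spaces, with the associator given by~$\omega$.

\begin{definition}[Twisted YD modules]\label{def:YD}
$ $

\begin{itemize}
\item A \emph{twisted Yetter-Drinfel$'$d module} over $(G,\omega)$ is a finite-dimensional space $M = \bigoplus_{g \in G} M_g$ with linear maps $M_g \to M_{g^x}$, $m \mapsto m \ast x$, for $x \in G$. They should satisfy $m \ast 1 = m$ and, for $m \in M_g$,
\begin{align}
(m \ast x) \ast y &= \gamma_g(x,y)\; m \ast (xy), \label{eqn:Action}\\
\gamma_g(x,y) &= \frac{\omega(g,x,y)\,\omega(x,y,g^{xy})}{\omega(x,g^x,y)}. \notag
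\end{align}
The category of such modules is denoted by $\YD(G,\omega)$.
\item The \emph{character} of~$M$ is the function on commuting pairs $(g,x)$ given by the trace $\chi_M(g,x)$ of the map $m \mapsto m \ast x$ on~$M_g$.
\item For a normal subgroup~$K$ of~$G$, the modules with $M_g = 0$ for all $g \notin K$ form a full subcategory $\MMM(K,G,\omega)$.
\end{itemize}
\end{definition}

Relation~\eqref{eqn:Action} is the hexagon axiom for a half-braiding, so $\YD(G,\omega)$ is the Drinfel$'$d center of $\Vect_G^\omega$. We use the following standard facts \cite{DPR,Majid,Mueger}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} $\YD(G,\omega)$ is a unitary modular category. The dimension of a module is its dimension as a vector space. One can take $D = |G|$, and then $\kappa = 1$. The braiding is
\begin{align}\label{eqn:Braiding}
\sigma(m \otimes n) = n \otimes m \ast h \qquad \text{for $n$ of degree $h$.}
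\end{align}
\item\label{F2} Choose one element~$g$ in each conjugacy class. A module~$M$ amounts to a family of $\gamma_g$-projective representations~$M_g$ of the centralizers $C_G(g)$. In particular, $M$ is determined up to isomorphism by~$\chi_M$.
\end{enumerate}

\begin{example}[Representations of a crossed module]
$ $

For $\omega = 1$, the category $\MMM(K,G,1)$ is P.~Bantay's representation category~\cite{Bantay} of the crossed module $\pi \colon K \hookrightarrow G$. Its objects are generalized Yetter-Drinfel$'$d modules in the sense of~\cite{LW}, with~$K$ coacting and~$G$ acting, and~\eqref{eqn:Braiding} is the braiding~\eqref{eqn:LW}.
\end{example}

For any~$\omega$, the category $\MMM(K,G,\omega)$ is a ribbon subcategory of $\YD(G,\omega)$. Its definition involves values of~$\omega$ outside~$K$. Its link invariants do not, and under a mild condition they do not involve~$\omega$ at all.

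\begin{definition}[Symmetric trivializations]
$ $

A \emph{symmetric trivialization} of~$\omega$ on~$K$ is a normalized $2$-cochain $\mu \colon K^2 \to U(1)$ with $\partial \mu = \omega|_K$, such that $\mu(g,h) = \mu(h,g)$ whenever $g,h \in K$ commute.
\end{definition}

\begin{theorem}[Links see only the coacting subgroup]\label{thm:Local}
$ $

Suppose that~$\omega$ has a symmetric trivialization on a normal subgroup~$K$. Then there is a ribbon functor
$$\Phi \colon \MMM(K,G,\omega) \to \YD(K,1)$$
such that $\chi_{\Phi(M)}$ is the restriction of~$\chi_M$ to the commuting pairs in~$K$. Hence the invariant of a link colored by objects of $\MMM(K,G,\omega)$ depends only on the link, on the group~$K$, and on these restricted characters.
\end{theorem}

\begin{proof}
First keep the maps $m \mapsto m \ast x$ for $x \in K$ only. This restricts a half-braiding from $\Vect_G^\omega$ to $\Vect_K^\omega$, so it defines a tensor functor
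$$\MMM(K,G,\omega) \to \YD(K,\omega|_K).$$
It is braided, because the element~$h$ in~\eqref{eqn:Braiding} lies in~$K$. It is ribbon, because on both sides the duality and the spherical structure are inherited from $\Vect_K^\omega$. On characters it acts by restriction.

Next, the cochain~$\mu$ turns the identity functor into a tensor equivalence $\Vect_K^\omega \to \Vect_K^1$. The induced braided equivalence $\YD(K,\omega|_K) \to \YD(K,1)$ keeps the underlying graded spaces. So it preserves dimensions, which determine the spherical structure, and it is therefore ribbon. It conjugates the half-braiding by~$\mu$. That is, it multiplies the map $m \mapsto m \ast x$ on~$M_g$ by $\mu(g,x)/\mu(x,g^x)$ or by its inverse, depending on conventions. This factor is~$1$ when~$g$ and~$x$ commute, so characters are unchanged.

Let~$\Phi$ be the composite. Ribbon functors preserve link invariants, and by~\ref{F2} the module $\Phi(M)$ is determined by its character.
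\end{proof}

\section{Twisted modules over a fibre product of $p$-groups}\label{sec:Fibre}

Fix an integer $N \ge 2$ and a prime $p \ge 5$. Put $\zeta = e^{2\pi i/p}$ and $B = \FF_p^{N+1}$. We begin with a group over~$B$ on which all alternating trilinear forms acquire symmetric trivializations. Copies of it will then be assembled over a much larger vector space.

\begin{definition}[The truncated Magnus group]
$ $

Consider the tensor algebra of~$B$ modulo all terms of degree at least~$4$. Let~$P$ be the multiplicative group of its elements
$$g = 1 + g_1 + g_2 + g_3, \qquad g_j \in B^{\otimes j}.$$
\end{definition}

One has
\begin{align}\label{eqn:Magnus}
(gh)_1 &= g_1 + h_1, & (gh)_2 &= g_2 + h_2 + g_1 \otimes h_1.
\end{align}
So $g \mapsto g_1$ is a surjective morphism $P \to B$. Its kernel is the additive group $B^{\otimes 2} \oplus B^{\otimes 3}$, of dimension $(N+1)^2(N+2)$.

\begin{lemma}[Trivializing alternating forms]\label{l:Magnus}
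$ $

\begin{enumerate}
\item If $g,h \in P$ commute, then $g_1$ and~$h_1$ are linearly dependent.
\item Let $\tau \colon B^{\otimes 3} \to \FF_p$ be alternating, and put $\nu(g,h) = -\tau(g_2 \otimes h_1)$. Then~$\zeta^\nu$ is a symmetric trivialization on~$P$ of the cocycle
$$(g,h,k) \mapsto \zeta^{\tau(g_1 \otimes h_1 \otimes k_1)}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In degrees~$2$ and~$3$, the equality $gh = hg$ reads
\begin{align}
g_1 \otimes h_1 &= h_1 \otimes g_1, \label{eqn:Deg2}\\
g_1 \otimes h_2 + g_2 \otimes h_1 &= h_1 \otimes g_2 + h_2 \otimes g_1. \label{eqn:Deg3}
\end{align}
The first claim follows from~\eqref{eqn:Deg2}.

The cochain~$\nu$ is normalized, and~\eqref{eqn:Magnus} gives
$$\nu(h,k) - \nu(gh,k) + \nu(g,hk) - \nu(g,h) = \tau(g_1 \otimes h_1 \otimes k_1).$$
It remains to compare $\nu(g,h)$ and $\nu(h,g)$ for commuting~$g$ and~$h$. If $g_1 = h_1 = 0$, both vanish. Otherwise we may assume $g_1 \ne 0$ and $h_1 = t g_1$ with $t \in \FF_p$. Put $y = h_2 - t g_2$. Then~\eqref{eqn:Deg3} becomes $g_1 \otimes y = y \otimes g_1$. Apply to the first tensor factor a linear form sending~$g_1$ to~$1$. This gives $y = y' \otimes g_1$ for some $y' \in B$. Therefore
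$$\nu(g,h) - \nu(h,g) = \tau(y \otimes g_1) = \tau(y' \otimes g_1 \otimes g_1) = 0. \qedhere$$
\end{proof}

Now let $A = \FF_p^r$, where~$r$ will be large. It is essential that the number of maps in the next lemma grows only linearly with~$r$.

\begin{lemma}[Few projections suffice]\label{l:Proj}
$ $

There are linear maps $\lambda_1,\ldots,\lambda_{Nr} \colon A \to B$ such that every subspace of~$A$ of dimension at most~$N$ is mapped injectively by one of them.
\end{lemma}

\begin{proof}
Choose the maps independently and uniformly at random, and fix such a subspace~$U$. One map kills some non-zero vector of~$U$ with probability at most $(p^N-1)p^{-N-1} < p^{-1}$. So all the maps fail on~$U$ with probability less than $p^{-Nr}$. Since~$U$ is spanned by~$N$ vectors, there are at most $p^{Nr}$ subspaces to consider. The total probability of failure is thus less than~$1$.
\end{proof}

\begin{definition}[The group~$G$ and the categories~$\C_\tau$]\label{def:G}
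$ $

\begin{itemize}
\item Fix maps~$\lambda_i$ as in Lemma~\ref{l:Proj}. For $g \in A \times P^{Nr}$, denote the coordinates by $\bar g \in A$ and $\pr_i(g) \in P$. Let~$G$ be the fibre product
$$G = \big\{\, g \in A \times P^{Nr} \;\big|\; (\pr_i(g))_1 = \lambda_i(\bar g) \text{ for all } i \,\big\}.$$
\item For an alternating trilinear form~$\tau$ on~$A$, put
$$\omega_\tau(g,h,k) = \zeta^{\tau(\bar g,\bar h,\bar k)}, \qquad \C_\tau = \YD(G,\omega_\tau).$$
\end{itemize}
\end{definition}

Trilinearity makes~$\omega_\tau$ a normalized $3$-cocycle. The morphism $G \to A$, $g \mapsto \bar g$ is onto, and its kernel~$Z$ is elementary abelian. One has
\begin{align}\label{eqn:Order}
|G| &= p^n, & n &= cr, & c &= 1 + N(N+1)^2(N+2).
\end{align}

\begin{proposition}[A common labeling of simple objects]\label{prop:Labels}
$ $

The set of characters of the simple objects of~$\C_\tau$ does not depend on~$\tau$.
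\end{proposition}

\begin{proof}
Suppose that $g,x \in G$ commute. Since $N \ge 2$, some~$\lambda_i$ is injective on the span of~$\bar g$ and~$\bar x$. Lemma~\ref{l:Magnus}, applied to $\pr_i(g)$ and $\pr_i(x)$, then shows that~$\bar g$ and~$\bar x$ are linearly dependent.

For the cocycle~$\omega_\tau$ one has $\gamma_g(y,z) = \zeta^{3\tau(\bar g,\bar y,\bar z)}$ for all $y,z \in G$. Hence
$$\gamma_g(x,y) = \gamma_g(y,x^y) = 1 \qquad \text{for all } x \in C_G(g),\ y \in G.$$
This has two consequences. First, $\gamma_g$ is identically~$1$ on $C_G(g)$. By~\ref{F2}, the simple modules supported on the class of~$g$ correspond to the ordinary irreducible characters~$\psi$ of $C_G(g)$. Second, for $m \in M_g$ and $x \in C_G(g)$,
$$(m \ast x) \ast y = m \ast (xy) = (m \ast y) \ast x^y,$$
so that $\chi_M(g^y,x^y) = \chi_M(g,x)$. The character of the simple module attached to $(g,\psi)$ therefore sends $(g^y,x^y)$ to $\psi(x)$, and vanishes on all other commuting pairs. This description does not involve~$\tau$.
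\end{proof}

\begin{notation}
From now on we label the simple objects of all the~$\C_\tau$ by the same set~$I$, matching those with equal characters. The dimensions $d_a = \sum_g \chi_a(g,1)$ are then independent of~$\tau$. If $a \in I$ is supported on the class of~$g$, we call $|a| = \bar g \in A$ its \emph{weight}.
\end{notation}

\begin{theorem}[Links with few colors do not detect~$\tau$]\label{thm:Links}
$ $

Let a link $L \subset S^3$ be colored by labels $a_1,\ldots,a_k \in I$ whose weights span a subspace of dimension at most~$N$. Then $\langle L;a_1,\ldots,a_k\rangle_{\C_\tau}$ does not depend on~$\tau$. This applies in particular to all colorings of all links with at most~$N$ components.
\end{theorem}

\begin{proof}
Let $U \subseteq A$ be the span of the weights, and let~$K$ be its preimage in~$G$. This is a normal subgroup, and all the colors lie in $\MMM(K,G,\omega_\tau)$. Choose~$i$ such that~$\lambda_i$ is injective on~$U$, and a linear map $\rho \colon B \to A$ such that $\rho\lambda_i$ is the identity on~$U$. Let~$\tau'$ be the pull-back of~$\tau$ along~$\rho$. For $g,h,k \in K$ one has
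$$\tau(\bar g,\bar h,\bar k) = \tau'\big((\pr_i g)_1,(\pr_i h)_1,(\pr_i k)_1\big).$$
So $\omega_\tau|_K$ is the pull-back along~$\pr_i$ of the cocycle which Lemma~\ref{l:Magnus} attaches to~$\tau'$. A group morphism sends commuting pairs to commuting pairs, so~$\omega_\tau$ has a symmetric trivialization on~$K$. By Theorem~\ref{thm:Local}, the invariant depends only on~$L$, $K$, and the characters~$\chi_{a_j}$. None of these depends on~$\tau$.
\end{proof}

It remains to see that the twists have survived globally. The space of forms~$\tau$ has dimension cubic in~$r$, and we will show that only a quadratic amount is lost.

\begin{theorem}[Many of the categories~$\C_\tau$ are inequivalent]\label{thm:Many}
$ $

The categories~$\C_\tau$ fall into at least
$$p^{\binom r3 - 4c^2r^2}$$
classes under braided equivalence. Consequently, for every~$N$ there exist arbitrarily many pairwise inequivalent unitary modular categories whose invariants agree, under one common labeling of the simple objects, on all links with at most~$N$ components.
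\end{theorem}

\begin{proof}
The forms~$\tau$ make up a group of order $p^{\binom r3}$. We follow them through three steps.

\noindent{\bf 1)} \emph{The morphism $\tau \mapsto [\zeta^\tau] \in H^3(A,\CC^*)$ is injective.} Indeed, on an abelian group the alternating product of a $3$-cocycle over the six permutations of its arguments depends only on its cohomology class. For~$\zeta^\tau$ this product is $\zeta^{6\tau}$, and~$6$ is invertible modulo~$p$.

\noindent{\bf 2)} \emph{The kernel of the inflation $H^3(A,\CC^*) \to H^3(G,\CC^*)$ has order at most $p^{n^2}$.} Consider the Lyndon-Hochschild-Serre spectral sequence of $Z \to G \to A$. Only two differentials end in position $(3,0)$. One starts from $H^1(A,\Hom(Z,\CC^*))$, and the other from a subgroup of $H^2(Z,\CC^*)$. Write $|Z| = p^z$, so that $n = r+z$. A $1$-cocycle is determined by its values on~$r$ generators of~$A$, so the first group has order at most $p^{rz}$. The second has order at most $p^{z(z-1)/2}$. Finally, $rz + z(z-1)/2 \le n^2$.

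\noindent{\bf 3)} \emph{For any group~$G$ of order~$p^n$, at most $p^{3n^2}$ classes $[\omega] \in H^3(G,\CC^*)$ give categories $\YD(G,\omega)$ which are braided equivalent to a fixed category~$\mathcal D$.} The modules concentrated in degree~$1$ form a Tannakian subcategory $\Rep G$ of $\YD(G,\omega)$. The de-equivariantization along it is $\Vect_G^\omega$ \cite[\S4.4]{DGNO}, and this fusion category determines~$[\omega]$ up to $\Aut(G)$ \cite[\S2.6]{EGNO}. So the image of $\Rep G$ in~$\mathcal D$ determines the $\Aut(G)$-orbit of~$[\omega]$.

Choose irreducible representations of~$G$ one by one, each time reducing the intersection of their kernels. After at most~$n$ steps their sum is faithful, and hence generates $\Rep G$. The category~$\mathcal D$ has at most $\dim \mathcal D = p^{2n}$ simple objects. So there are at most $p^{2n^2}$ possible images of $\Rep G$. Since~$G$ is generated by~$n$ elements, $|\Aut(G)| \le p^{n^2}$. This proves the claim.

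By the three steps, each braided equivalence class contains~$\C_\tau$ for at most $p^{4n^2}$ forms~$\tau$. Together with~\eqref{eqn:Order}, this gives the bound. The constant~$c$ depends on~$N$ only, so the bound tends to infinity with~$r$. The last assertion now follows from Theorem~\ref{thm:Links}.
\end{proof}

\begin{example}[The Whitehead link and the Borromean rings]
$ $

For $N = 2$ one gets inequivalent categories with the same triple $(S,T,W)$ and the same invariants of all knots. For $N = 3$ they also share the Borromean tensor of~\cite{KMS}. One of the categories can always be taken to be the untwisted category~$\C_0$.
\end{example}

\begin{remark}[Forgetting the braiding]
$ $

Many of the~$\C_\tau$ are inequivalent even as fusion categories. Indeed, the Drinfel$'$d center of~$\C_\tau$ does not depend on the braiding, and it is
$$\C_\tau \boxtimes \C_\tau^{\operatorname{rev}} \simeq \YD(G \times G,\, \omega_\tau \times \omega_\tau^{-1}).$$
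Applying Step~3 to $G \times G$, one finds at least $p^{\binom r3 - 13c^2r^2}$ classes under tensor equivalence.
\end{remark}

\section{Three-manifolds and mapping class groups}\label{sec:Manifolds}

A $3$-manifold with small homology may come with a surgery presentation having many components. Theorem~\ref{thm:Links} still applies to it, because most colorings of the surgery link cancel out. We keep the notations of Section~\ref{sec:Fibre}, and take $D = |G|$.

\begin{theorem}[Manifolds with small homology do not detect~$\tau$]\label{thm:Manifolds}
$ $

Let~$L$ be a possibly empty link in a closed $3$-manifold~$Y$, colored by labels from~$I$. If $\dim H_1(Y \setminus L;\FF_p) \le N$, then $\RT_{\C_\tau}(Y,L)$ does not depend on~$\tau$.
\end{theorem}

\begin{proof}
Present $(Y,L)$ by a link $L' \cup L$ in~$S^3$, with linking matrix $(\ell_{ij})$. By~\ref{F1}, the factor in front of the bracket in~\eqref{eqn:RT} is independent of~$\tau$. Split the Kirby color by weights:
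$$\Omega = \sum\nolimits_{\alpha \in A} \Omega_\alpha, \qquad \Omega_\alpha = \sum\nolimits_{|a| = \alpha} d_a\, a.$$
The bracket becomes a sum of terms in which each component~$j$ of $L' \cup L$ has a definite weight~$\alpha_j$. We claim that such a term vanishes unless
\begin{align}\label{eqn:Homology}
\sum\nolimits_j \ell_{ij}\alpha_j = 0 \qquad \text{for every component $i$ of $L'$.}
\end{align}

For $\xi \in \Hom(A,\CC^*)$, let~$\II_\xi$ be the one-dimensional module of degree $1 \in G$ on which~$x$ acts by $\xi(\bar x)$. It has dimension~$1$, trivial twist, and trivial self-braiding. By~\eqref{eqn:Braiding}, its double braiding with a module of weight~$\alpha$ is the scalar $\xi(\alpha)$. Tensoring with~$\II_\xi$ permutes the simple objects of each weight and preserves their dimensions. So it fixes every~$\Omega_\alpha$.

It follows that our term does not change if we add a parallel copy of the component~$i$, colored by~$\II_\xi$. On the other hand, this copy can be unlinked and unknotted by crossing changes, and then deleted. This produces the factor $\xi(\sum_j \ell_{ij}\alpha_j)$. If~\eqref{eqn:Homology} fails, the factor differs from~$1$ for some~$i$ and~$\xi$, and the claim follows.

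Now, $H_1(Y \setminus L;\ZZ)$ is generated by the meridians~$m_j$ of $L' \cup L$, subject to the relations $\sum_j \ell_{ij}m_j = 0$ for the components~$i$ of~$L'$. Under condition~\eqref{eqn:Homology}, the assignment $m_j \mapsto \alpha_j$ thus defines a linear map $H_1(Y \setminus L;\FF_p) \to A$. So the~$\alpha_j$ span a subspace of dimension at most~$N$, and Theorem~\ref{thm:Links} applies to every coloring which occurs in the term.
\end{proof}

Take a closed oriented surface~$\Sigma$ of genus~$g$ with~$k$ marked points, each carrying a tangent direction and a label from~$I$. Consider the group of mapping classes fixing these points and directions. Since $\kappa = 1$ and~$\C_\tau$ is unitary, this group acts on the state space of~$\Sigma$ by a genuine unitary representation \cite[Chapter~IV]{Turaev}.

\begin{corollary}[Small surfaces do not detect~$\tau$]\label{cor:MCG}
$ $

If $2g+k+1 \le N$, then the isomorphism class of this representation does not depend on~$\tau$.
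\end{corollary}

\begin{proof}
The trace of a mapping class is $\RT_{\C_\tau}(Y,L)$, where~$Y$ is its mapping torus and~$L$ is swept out by the marked points \cite[Chapter~III]{Turaev}. The complement $Y \setminus L$ fibres over the circle, with fibre the punctured surface. So its fundamental group is generated by $2g+k+1$ elements. By Theorem~\ref{thm:Manifolds}, the character of the representation is independent of~$\tau$. A finite-dimensional unitary representation is determined by its character.
\end{proof}

\section{Categorical reconstruction}\label{sec:Cat}

In this section~$\C$ and~$\C'$ are arbitrary modular categories, not necessarily unitary, with sets of simple objects~$I$ and~$I'$. We show that topological invariants become complete once the bound~$N$ is removed. Two known results are needed.

\begin{enumerate}[label=(F\arabic*),start=3]
\item\label{F3} \emph{Encirclement} \cite[\S3.1]{BK}. A strand colored by an object~$X$ and encircled by a $0$-framed unknot colored by~$\Omega$ equals $(\dim \C)\, \Pi_X$. Here~$\Pi_X$ is the projector of~$X$ onto its $\II$-isotypic component.
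\item\label{F4} \emph{Ocneanu rigidity} \cite[Theorem~2.31]{ENO}. A fusion category has finitely many tensor autoequivalences, up to monoidal isomorphism.
\end{enumerate}

\begin{theorem}[Links determine a modular category]\label{thm:AllLinks}
$ $

Suppose that a bijection $I \to I'$ matches the invariants of all colored links in~$S^3$. Then it is induced by a ribbon equivalence $\C \to \C'$.
\end{theorem}

\begin{proof}
Identify~$I'$ with~$I$. The two categories share the numbers $d_a$, $\theta_a$, and~$s_{ab}$. Since~$s$ is invertible, the relations
\begin{align}\label{eqn:Verlinde}
s_{ax}s_{bx}/d_x = \sum\nolimits_c N_{ab}^c\, s_{cx}
\end{align}
show that they share the fusion coefficients~$N_{ab}^c$. Hence they also have the same unit label and the same dual labels.

\noindent{\bf 1)} \emph{Categories as orbits.} Put $V_{ab}^c = \CC^{N_{ab}^c}$ and $\Gamma = \prod_{a,b,c} \GL(V_{ab}^c)$. Identify~$V_{ab}^c$ with $\Hom_{\C}(c,a \otimes b)$ by choosing a basis~$(\varphi_i)$. Let $\varphi_i^* \colon a \otimes b \to c$ be the dual basis, so that $\varphi_i^*\varphi_j = \delta_{ij}\Id_c$. The associator, the braiding, and the unit constraints of~$\C$ become isomorphisms
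\begin{gather*}
\bigoplus\nolimits_e V_{ab}^e \otimes V_{ec}^u \to \bigoplus\nolimits_f V_{bc}^f \otimes V_{af}^u,\\
V_{ab}^c \to V_{ba}^c, \qquad \CC \to V_{\II a}^a, \qquad \CC \to V_{a \II}^a.
\end{gather*}
Each block of these maps and of their inverses is a vector in a tensor product of spaces~$V_{ab}^c$ and their duals. Together the blocks form a point~$x_{\C}$ of a finite-dimensional $\Gamma$-module~$\VV$. The category~$\C'$ gives a point~$x_{\C'}$ of the same module. If the two points lie in one orbit, then there is a braided equivalence preserving the labels. It is ribbon, since the twists agree.

The group~$\Gamma$ is reductive, so invariant polynomials separate its closed orbits. It thus suffices to prove the next two claims.

\noindent{\bf 2)} \emph{The orbits of~$x_{\C}$ and~$x_{\C'}$ are closed.} Take a point~$x$ in the closure of $\Gamma x_{\C}$. The pentagon, triangle, and hexagon axioms are polynomial conditions, and so is the requirement that our maps be inverse to each other. So~$x$ defines a semisimple braided monoidal category~$\C_x$ with the fusion rules of~$\C$.

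This category is rigid. Indeed, consider the block of the associator of $(a,a^*,a)$ with $u = a$ and $e = f = \II$, and the corresponding block of its inverse. They are maps in opposite directions between two lines. Their composite is a $\Gamma$-invariant scalar. It is non-zero at~$x_{\C}$, and hence at~$x$. So in~$\C_x$, non-zero morphisms $\II \to a \otimes a^*$ and $a^* \otimes a \to \II$ have non-zero zigzag composites. Rescale them so that one zigzag is the identity. The other is then a non-zero idempotent scalar, so it is the identity too.

Thus~$\C_x$ is a fusion category. Let $\Gamma_0 \subseteq \Gamma$ consist of the elements acting on~$V_{ab}^c$ by $t_at_b/t_c$, for some $t \colon I \to \CC^*$ with $t_{\II} = 1$. This subgroup acts trivially on~$\VV$. An element of the stabilizer of~$x$ is a tensor structure on the identity functor of~$\C_x$, and two such structures are isomorphic exactly when they differ by an element of~$\Gamma_0$. By~\ref{F4}, $\Gamma_0$ has finite index in the stabilizer. So all orbits in the closure of $\Gamma x_{\C}$ have dimension $\dim \Gamma - \dim \Gamma_0$. The boundary of an orbit consists of orbits of smaller dimension, so here it is empty. The same argument applies to~$x_{\C'}$.

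\noindent{\bf 3)} \emph{Every invariant polynomial takes the same value at~$x_{\C}$ and~$x_{\C'}$.} By the first fundamental theorem for general linear groups, the invariants are spanned by complete contractions. To form one, take a tensor product of blocks and pair each factor~$V_{ab}^c$ with a dual factor.

An entry of a block is a scalar endomorphism of a simple object~$u$, composed of morphisms~$\varphi_i$, $\varphi_j^*$ and of constraints. It equals $d_u^{-1}$ times its trace. This trace is the invariant of a closed ribbon graph with coupons~$\varphi_i$ and~$\varphi_j^*$. So, up to a monomial in the~$d_u^{-1}$, a complete contraction is the invariant of a disjoint union of such graphs. Its coupons come in pairs $(\varphi_i,\varphi_i^*)$, with a summation over~$i$ for each pair.

Consider one pair, and put $X = a \otimes b \otimes c^*$. Bending the legs colored by~$c$ turns the two coupons into morphisms $\psi_i \colon \II \to X$ and $\psi_i^* \colon X \to \II$, with $\psi_i^*\psi_j = \delta_{ij}d_c$. Hence
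$$\sum\nolimits_i \psi_i\psi_i^* = d_c\, \Pi_X.$$
Move one coupon by an isotopy, dragging its legs along, until the two form the composite $\psi_i\psi_i^*$. By~\ref{F3}, the sum over~$i$ can then be replaced with three parallel strands encircled by~$\Omega$, at the cost of a factor $d_c/\dim \C$.

Do this for every pair, and erase the strands colored by~$\II$. What remains is a colored link. The link and the accumulated factor are given by the same recipe for~$\C$ and for~$\C'$. So the contraction takes the same value at both points.
\end{proof}

Closed $3$-manifolds see slightly less, for the following reason.

\begin{definition}[Sign twists]\label{def:Sign}
$ $

A \emph{sign grading} of~$\C$ is a map $\varepsilon \colon I \to \{\pm 1\}$ such that $\varepsilon(c) = \varepsilon(a)\varepsilon(b)$ whenever $N_{ab}^c \ne 0$. Endow the category $\sVect$ of super vector spaces with the identity twist, so that the odd line has dimension~$-1$. The \emph{sign twist}~$\C^\varepsilon$ is the ribbon subcategory of $\C \boxtimes \sVect$ whose simple objects are the products of $a \in I$ with the line of dimension $\varepsilon(a)$.
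\end{definition}

In $\sVect$, the invariant of a link is the product of the dimensions of its colors. Therefore
\begin{align}\label{eqn:Sign}
\langle L;a_1,\ldots,a_k\rangle_{\C^\varepsilon} = \varepsilon(a_1)\cdots\varepsilon(a_k)\, \langle L;a_1,\ldots,a_k\rangle_{\C}.
\end{align}
In particular, $\C^\varepsilon$ is modular. The signs in~\eqref{eqn:Sign} cancel against those in the Kirby color. So, for the same choice of~$D$, the categories~$\C$ and~$\C^\varepsilon$ give the same invariants of closed $3$-manifolds. We now show that this is the only ambiguity.

\begin{theorem}[Closed $3$-manifolds determine a modular category up to signs]\label{thm:Closed}
$ $

Choose square roots~$D$ and~$D'$ for~$\C$ and~$\C'$. Then $\RT_{\C}(Y) = \RT_{\C'}(Y)$ for all closed $3$-manifolds~$Y$ if and only if $D = D'$ and~$\C'$ is ribbon equivalent to a sign twist of~$\C$.
\end{theorem}

\begin{proof}
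One direction has just been explained. Suppose that the invariants agree.

\noindent{\bf 1)} \emph{Normalizations.} The invariant of~$S^3$ is~$D^{-1}$, so $D = D'$. The twists of both categories are roots of unity \cite[\S3.1]{BK}. Let $t > 0$ be a multiple of all their orders. Surgery on the $t$-framed unknot gives a manifold with invariant~$\kappa^{-1}$, so $\kappa = \kappa'$. By~\eqref{eqn:RT}, every link colored entirely by Kirby colors has the same invariant in~$\C$ and in~$\C'$.

\noindent{\bf 2)} \emph{Forcing colors to coincide.} Put
$$w(a) = d_a^2, \qquad J_L(a_1,\ldots,a_k) = \frac{\langle L;a_1,\ldots,a_k\rangle}{d_{a_1}\cdots d_{a_k}}.$$
By an \emph{expression} we mean a formula built from symbols $J_L(x_{j_1},\ldots,x_{j_k})$, with repeated variables allowed, by means of products, linear combinations, and weighted sums $\sum_x w(x)(\cdots)$. An expression can be evaluated in either category. We claim that the two values agree if it has no free variables.

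The function~$J$ is multiplicative under split unions, and equals~$1$ on the $0$-framed unknot. So it is enough to treat a sum
\begin{align}\label{eqn:Moment}
\sum\nolimits_{x_1,\ldots,x_m} w(x_1)\cdots w(x_m)\, J_L(x_{j_1},\ldots,x_{j_k})
\end{align}
in which each variable~$x_j$ colors $k_j \ge 1$ components of~$L$. For each~$j$, join these components into one by $k_j - 1$ oriented bands, and encircle every band by a $0$-framed unknot. Color the whole resulting link~$\widetilde L$ by~$\Omega$. On $a \otimes a^*$, the projector~$\Pi$ is $d_a^{-1}$ times an evaluation followed by a coevaluation. So by~\ref{F3}, an encircled band colored by~$a$ can be cut, at the cost of a factor $D^2/d_a$. Cutting all the bands gives back~$L$. The variable~$x_j$ then carries the factor $d_{x_j}^{2-k_j}$, as it does in~\eqref{eqn:Moment}. Hence~\eqref{eqn:Moment} equals $D^{2(m-k)}\langle \widetilde L\rangle$, and the claim follows from Step~1.

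\noindent{\bf 3)} \emph{Matching the labels.} Let~$H^{\pm}$ be the two $0$-framed Hopf links. The identity $\sum_z s_{xz}s_{y^*z} = D^2\delta_{xy}$ shows that the expression
$$E(x,y) = D^{-2}\sum\nolimits_z w(z)\, J_{H^+}(x,z)\, J_{H^-}(y,z)$$
has the value $\delta_{xy}/w(x)$ in both categories. In particular $E(x,x) = 1/w(x)$. Choose a polynomial sending $1/w$ to~$w$ for each of the finitely many values~$w$ taken on~$I$ or~$I'$. Using it, one writes $w(x)$ and~$\delta_{xy}$ as expressions, valid in both categories. Unweighted sums are expressions too, since the weight can be cancelled by $E(x,x)$. Summing the constant~$1$, we get $|I| = |I'|$; call this number~$m$.

Take finitely many expressions $F_1,\ldots,F_l$ in the variables $x_1,\ldots,x_m$. By Step~2, for every polynomial~$Q$ the sums of $Q(F_1,\ldots,F_l)$ over~$I^m$ and over~$(I')^m$ are equal. By interpolation, the vector $(F_1,\ldots,F_l)$ takes the same set of values on~$I^m$ and on~$(I')^m$. Include among the~$F_i$ all the $\delta_{x_ix_j}$ and $w(x_j)$, and all the $J_L(x_{j_1},\ldots,x_{j_k})$ for~$L$ in a given finite set of links. Evaluate at an enumeration of~$I$, and take a point of~$(I')^m$ with the same values. This gives a bijection $I \to I'$ preserving~$w$ and these~$J_L$. There are only finitely many bijections, so one of them preserves~$w$ and~$J_L$ for all links~$L$ at once.

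\noindent{\bf 4)} \emph{The signs.} Identify~$I'$ with~$I$ by this bijection. Then $d'_a = \varepsilon(a)d_a$ with $\varepsilon(a) = \pm 1$, and the link invariants of~$\C'$ are given by the right-hand side of~\eqref{eqn:Sign}. In particular $s'_{ab} = \varepsilon(a)\varepsilon(b)s_{ab}$. By~\eqref{eqn:Verlinde}, the fusion coefficients of~$\C'$ are $\varepsilon(a)\varepsilon(b)\varepsilon(c)N_{ab}^c$. They are non-negative, so~$\varepsilon$ is a sign grading. Thus~$\C'$ and~$\C^\varepsilon$ have the same link invariants, and Theorem~\ref{thm:AllLinks} completes the proof.
\end{proof}

\begin{corollary}[Turaev-Viro invariants and Morita equivalence]\label{cor:TV}
$ $

Take two spherical fusion categories in which all simple objects have positive dimensions, for instance two unitary ones. They have the same Turaev-Viro invariants of closed $3$-manifolds if and only if they are Morita equivalent.
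\end{corollary}

\begin{proof}
The Turaev-Viro invariant of a spherical fusion category~$\mathcal A$ is the Reshetikhin-Turaev invariant of its center, with $D = \dim \mathcal A$ \cite{TV}. Two fusion categories are Morita equivalent exactly when their centers are braided equivalent \cite[Theorem~3.1]{ENO2}. In our case the dimensions in both centers are positive, so they are the Frobenius-Perron dimensions. Hence any braided equivalence between the centers is ribbon and preserves~$D$. Moreover, the grading~$\varepsilon$ in Theorem~\ref{thm:Closed} must be trivial. The claim now follows from that theorem.
\end{proof}

Altogether, any two inequivalent modular categories are told apart by links, but the number of components required cannot be bounded in advance. Our examples are large. Taking $r = 25c^2$ in Theorem~\ref{thm:Many}, one defeats all $N$-component links with a group of order $p^{O(N^{12})}$. We do not know how fast the required number of components really grows with $\dim \C$. Nor do we know whether the same phenomenon occurs among the untwisted categories $\YD(G,1)$, with the group varying in place of the cocycle.

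\end{document}
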